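\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\upshape(\arabic*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\arsinh}{arcsinh}
\DeclareMathOperator{\arcosh}{arccosh}
\DeclareMathOperator{\tr}{tr}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathcal{C}}

\begin{document}

\title{A $k$-systole has at most $k+1$ self-intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 30F10. Secondary: 53C22, 57K20}
\keywords{closed geodesics, hyperbolic surfaces, self-intersections}

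\begin{abstract}
On an orientable hyperbolic surface of finite type, a shortest closed geodesic with at least $k$ self-intersections has at most $k+1$ of them. This holds for every $k\ge1$, with or without cusps, and it proves a conjecture of Erlandsson and Parlier. When there is a cusp, the number is exactly $k$ beyond a threshold that does not depend on the systole. On the thrice punctured sphere it is exactly $k$ for every $k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complete orientable hyperbolic surface of finite type with non-abelian fundamental group. We take closed geodesics to be primitive and count their self-intersections with multiplicity. For $k\ge1$, a \emph{$k$-systole} is a closed geodesic which is shortest among those with at least $k$ self-intersections. We write $I(k,X)$ for the largest self-intersection number of a $k$-systole. How far $I(k,X)$ can exceed $k$ is a problem going back to Buser \cite{Buser} and Basmajian \cite{Bas93}.

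Buser proved that $I(1,X)=1$. Parlier, Vo and Xu \cite{PVX} proved that $I(k,X)=k$ for $k\le4$ on pairs of pants. Erlandsson and Parlier \cite{EP} gave a universal bound which is linear in $k$, and Chen \cite{Chen} lowered it to $(128+o(1))k$. Erlandsson and Parlier also conjectured that $I(k,X)/k\to1$ on every surface, and they expected $I(k,X)-k$ to be unbounded on compact ones. For surfaces with a cusp, Vo \cite{Vo} showed that $I(k,X)=k$ once $k$ exceeds a constant $K(X)$, which tends to infinity as the systole tends to $0$.

Our main result needs neither a cusp nor a threshold. It proves the conjecture of Erlandsson and Parlier, and shows that the expected unboundedness does not occur.

\begin{theorem}\label{thm:main}
For every $X$ and every $k\ge1$,
\[
I(k,X)\le k+1.
\]
Moreover, of any two consecutive values of $k$, at least one satisfies $I(k,X)=k$.
\end{theorem}

The plan of shortening a $k$-systole by smoothing a crossing comes from Parlier and Vo \cite{PV}. That preprint announced the equality $I(k,X)=k$, but the later papers \cite{ANC,PVX} treat the question as open, and we use no result from it. The closest earlier work is by Arenas and Neumann-Coto \cite{ANC}. They found smoothings that lose exactly one intersection for arcs with fixed endpoints, for systems with two intersecting components, and for some closed curves. They asked whether such a smoothing always exists. We obtain one for every closed geodesic from a dimension count. A geodesic has more crossings than complementary discs, so its angles can be moved, keeping the angle sum of every disc fixed, until one crossing flattens.

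Next we sharpen Vo's theorem itself. Let $\tau$ and $\kappa$ be loops around two boundary components of an essential embedded pair of pants, oriented so that $\kappa*\tau$ is a figure eight. The geodesic homotopic to $\kappa*\tau^k$ has exactly $k$ self-intersections (see \cite{Bas13,Vo}). We call it a \emph{$k$-corkscrew around $\tau$}.

\begin{theorem}\label{thm:cusp}
There is a universal constant $C$ with the following property. Suppose that $X$ has a cusp, and let $h$ be the supremum of the lengths of embedded horocycles around it. If
\[
k\ge C\sqrt{h}\,(\log h)^{3/2},
\]
then every $k$-systole $\gamma$ of $X$ satisfies:
\begin{enumerate}
\item $\gamma$ has exactly $k$ self-intersections;
\item $\gamma$ is a $k$-corkscrew around a cusp or around a simple closed geodesic of length at most $C(\log h)/k$.
\end{enumerate}
\end{theorem}

For conclusion (2) this threshold is optimal up to the value of $C$ (Example \ref{ex:sharp}). If also $k>C(\log h)/\mathrm{sys}(X)$, the corkscrew winds around a cusp, and we recover the main theorem of \cite{Vo}. The threshold for the self-intersection number, however, no longer involves the systole.

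\begin{corollary}\label{cor:top}
There is a universal constant $C'$ such that $I(k,X)=k$ whenever $X$ has finite area, genus $g$ and $n\ge1$ cusps, and $k\ge C'\sqrt{2g+n}\,(\log(2g+n))^{3/2}$.
\end{corollary}

Finally, Vo pointed out that no surface was known to satisfy $I(k,X)=k$ for all $k$. For the thrice punctured sphere she obtained the range $k\ge10^{35}$. Following \cite{BPV,SW}, Shen \cite{Shen} proved that the length bound below holds on all surfaces for more than $1750$ self-intersections, which gives the range $k>1750$. We cover the whole range.

\begin{theorem}\label{thm:sphere}
On the thrice punctured sphere $Y$, a closed geodesic with $n$ self-intersections has length at least $2\arcosh(2n+1)$. For every $k\ge1$, the $k$-systoles of $Y$ have length $2\arcosh(2k+1)$, and $I(k,Y)=k$.
\end{theorem}

We do not decide whether the value $k+1$ in Theorem \ref{thm:main} ever occurs; see Remark \ref{rem:open}.

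Section \ref{sec:prelim} contains lemmas on angles and on collars. Theorems \ref{thm:main} and \ref{thm:sphere} are proved in Section \ref{sec:main}, using only the lemmas on angles. Theorem \ref{thm:cusp} is proved in Section \ref{sec:cusp}. Section \ref{sec:remarks} gives the corollary, the example and a closing remark.

\section{Preliminary computations}\label{sec:prelim}

Write $X=\HH/\Gamma$. For a closed curve $\gamma$, let $T(\gamma)\ge2$ be the absolute value of the trace of its class in $\Gamma$. For a closed geodesic, $T(\gamma)=2\cosh(\ell(\gamma)/2)$.

\subsection{Angles on diagrams}

A \emph{diagram} is a finite collection of immersed circles in $X$, its \emph{components}, whose only multiple points are transverse double points, its \emph{crossings}. The connected pieces of its complement are its \emph{faces}. A \emph{disc face} is a simply connected face; it is relatively compact because $X$ has finite type. Each crossing has four \emph{corners}.

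An \emph{angle structure} assigns to each corner $c$ a number $e(c)\in(0,\pi)$, thought of as an exterior angle, so that:
\begin{enumerate}[label=\upshape(A\arabic*)]
\item $e(c)+e(c')=\pi$ whenever $c$ and $c'$ are adjacent corners at a crossing;
\item the sum of $e$ over the corners of each disc face is greater than $2\pi$.
\end{enumerate}
By (A1), the four angles at a crossing add up to $2\pi$. A diagram is \emph{admissible} if it has an angle structure. A \emph{smoothing} at a crossing rounds off two opposite corners and joins the other two by a channel. It is \emph{admissible} if the new diagram is.

The first lemma is an instance of the classical combinatorial Gauss--Bonnet argument (see for instance \cite{MW}).

\begin{lemma}\label{lem:taut}
Let $D$ be an admissible diagram.
\begin{enumerate}
\item The components of $D$ are non-contractible and primitive, and their lifts to $\HH$ are embedded lines.
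\item Two distinct lifts meet at most once. They meet if and only if their stabilizers are generated by hyperbolic elements with crossing axes.
\end{enumerate}
In particular, a component with $n\ge1$ self-crossings is homotopic to a closed geodesic with exactly $n$ self-intersections.
\end{lemma}

\begin{proof}
Lift the angles to the preimage $\widetilde D\subset\HH$. A bounded simply connected face of $\widetilde D$ projects homeomorphically to a disc face of $D$, so it satisfies (A2).

No connected piece of $\widetilde D$ is compact. Otherwise take an innermost compact piece, with $V$ crossings. By Euler's formula it encloses $V+1$ simply connected faces. Their angles add up to more than $2\pi(V+1)$, whereas all corners of the piece add up to $2\pi V$.

Let $\Delta$ be a disc bounded by a simple closed curve in $\widetilde D$. By the previous paragraph $\widetilde D\cap\Delta$ is connected, so the faces in $\Delta$ are discs. Give each corner the interior angle $\pi-e(c)$. By (A2), a face $f$ with $n_f$ corners has interior angle sum less than $(n_f-2)\pi$. If $\Delta$ has $V_0$ crossings in its interior and $V_1$ on its boundary, Euler's formula gives $\sum_f(n_f-2)=2V_0+V_1-2$. Let $a(p)$ be the total interior angle of $\Delta$ at a boundary crossing $p$. Adding the inequalities for all the faces gives
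\[
\sum_{p\in\partial\Delta}(\pi-a(p))>2\pi .
\]
A term vanishes where $\partial\Delta$ goes straight, and is less than $\pi$ where it turns. So $\partial\Delta$ turns at least three times. It follows that each lift is an embedded line, and that two lifts meet at most once.

Two distinct lifts with commuting stabilizers are invariant under a common non-trivial element. They cannot meet infinitely often, so they are disjoint. If a component were homotopic to $g^m$ with $m\ge2$, its lift to the annulus $\HH/\langle g\rangle$ would have a double point, giving two such lifts that meet. So the components are primitive. If the stabilizers of two lifts do not commute, the lifts have no common end at infinity. They then meet an odd number of times exactly when both stabilizers are hyperbolic with crossing axes. This proves (2). The last statement follows by counting $\Gamma$-orbits of pairs of lifts.
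\end{proof}

\begin{lemma}\label{lem:geodesic}
A closed geodesic $\gamma$ with $n$ self-intersections is homotopic to an admissible diagram $D$ with $n$ crossings and with the following property. If a curve $\gamma'$ is obtained from $D$ by smoothing crossings and discarding components, then either $T(\gamma')<T(\gamma)$, or $\gamma'$ is homotopic to $\gamma^{\pm1}$.
\end{lemma}

\begin{proof}
If $\gamma$ has only double points, take $D=\gamma$ with its hyperbolic exterior angles. On a disc face they add up to $2\pi$ plus the area.

In general, make a $C^2$-small perturbation near each point of higher multiplicity. Do this so that the branches are in general position and remain geodesic in a small fixed disc about that point, and use the hyperbolic angles again. A disc face is now either a small geodesic polygon or a perturbation of a disc face of $\gamma$. In the second case its area is bounded below, while the total geodesic curvature of its sides is as small as we like. Gauss--Bonnet gives (A2) in both cases.

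The curve $\gamma'$ is homotopic to a closed path in the graph $\gamma$ which uses each edge at most once. Unless this path is $\gamma^{\pm1}$, it has a corner, and so it can be shortened.
\end{proof}

A \emph{variation} of a diagram is a real function $v$ on its corners which takes opposite values on adjacent corners. The variations form a vector space with one dimension for each crossing. For a face $f$, let $v(f)$ be the sum of $v$ over the corners of $f$.

\begin{lemma}\label{lem:flatten}
Let $D$ be admissible, and let $v\ne0$ be a variation with $v(f)\ge0$ for every disc face $f$. Then $D$ has an admissible smoothing at a crossing where $v\neq0$.
\end{lemma}

\begin{proof}
Angle structures form an open set, with one parameter for each crossing. So we can choose one, $e$, for which the angles $e+tv$ leave $(0,\pi)$ at different times $t>0$ at different crossings. Let $t_0$ be the first of these times and $q$ the corresponding crossing. The function $e'=e+t_0v$ satisfies (A1) and (A2), and takes values in $(0,\pi)$ away from $q$. At $q$, two opposite corners have $e'=0$ and the other two have $e'=\pi$.

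Round off the corners with $e'=0$ and join the others by a channel. We check that $e'$ satisfies (A2) on the new diagram. Losing a corner with $e'=0$ changes no angle sum, so only the face $f$ containing the channel needs attention. Let $f_1,f_2$ be the old faces at the ends of the channel. If $f_1=f_2$, or if one of them is not a disc, then $f$ is not a disc. If they are distinct discs, the angle sum of $f$ is greater than $2\pi+2\pi-\pi-\pi=2\pi$.
\end{proof}

Part (2) of the next lemma is the counterpart for angle structures of \cite[Theorem D]{ANC}, which is proved there with maximal hyperbolic angles.

\begin{lemma}\label{lem:exists}
Let $D$ be admissible.
\begin{enumerate}
\item If $D$ has a crossing, then it has an admissible smoothing.
\item If $D$ consists of two curves $\alpha$ and $\beta$ which cross, then it has an admissible smoothing at a crossing of $\alpha$ with $\beta$.
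\end{enumerate}
\end{lemma}

\begin{proof}
(1) If there are $V\ge1$ crossings, the angles add up to $2\pi V$. By (A2) there are fewer than $V$ disc faces. So the linear equations $v(f)=0$, one for each disc face, have a solution $v\ne0$. Apply Lemma \ref{lem:flatten}.

(2) Put $v=0$ at self-crossings. At a crossing of $\alpha$ with $\beta$, put $v(c)=1$ if turning counterclockwise inside $c$ leads from $\alpha$ to $\beta$, and $v(c)=-1$ otherwise. The boundary of a disc face passes alternately from $\alpha$ to $\beta$ and from $\beta$ to $\alpha$, and these two kinds of corner have opposite signs. Hence $v(f)=0$, and Lemma \ref{lem:flatten} applies.
\end{proof}

\subsection{Strands in collars}

Strands and winding numbers are used here much as in \cite{Bas13,EP,Vo}. Let $\tau$ be a simple closed geodesic of length $s$, or a cusp. For a cusp we put $s=0$. The \emph{core} is the geodesic itself, or the horocycle of length $1$. The \emph{winding number} of an arc is the length of its orthogonal projection to the core, measured in $\HH$, divided by the length of the core. It is a real number. Put
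\[
f_s(w)=\frac2s\sinh\frac{ws}2,\qquad f_0(w)=w .
\]
This function increases with $w$ and with $s$.

The \emph{collar} of a cusp is the closed horoball bounded by the core. For $0<s<1/2$, the collar of $\tau$ is its closed $\rho$-neighborhood, where $s\cosh\rho=1$. In both cases the boundary curves have length $1$. By the collar theorem \cite[Chapter 4]{Buser}, the collars are embedded, their lifts are convex sets at mutual distance more than $1$, and the injectivity radius outside them has a universal positive lower bound.

A \emph{strand} is a geodesic arc in a collar with both endpoints on the boundary. It is \emph{returning} if they lie on the same boundary curve, and \emph{transverse} otherwise. We write $F(\sigma)=e^{\ell(\sigma)/2}$.

\begin{lemma}\label{lem:strand}
Let $\sigma$ be a strand with winding number $w$.
\begin{enumerate}
\item If $\sigma$ is returning, then $f_s(w)\le F(\sigma)\le f_s(w)+1$. If it is transverse, then $F(\sigma)\ge\cosh(ws/2)/s$. In both cases $F(\sigma)\ge f_s(w)/2\ge w/2$ and $ws\le\ell(\sigma)$.
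\item The strand $\sigma$ has at most $w$ self-intersections, and none if it is transverse. It meets another strand, of winding number $w'$, at most $w+w'+1$ times. If $\sigma$ is returning, they meet at most $2w+2$ times.
\item A convex set which avoids the interior of a lifted collar projects to an interval of winding number at most $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The distance formula gives $2\sinh(\ell(\sigma)/2)=f_s(w)$ for a returning strand and $\cosh(\ell(\sigma)/2)=\cosh(ws/2)/s$ for a transverse one. Projection to a geodesic does not increase length.

(2) In a lifted collar, two lifts meet at most once, and only if their projections overlap. A lift that crosses a returning lift has an endpoint in the boundary interval which the latter cuts off. Count the translates for which this happens.

(3) The set lies in a half-plane avoiding the interior of the lifted collar. If $s>0$, the half-plane projects to a segment of length at most $2\arsinh(1/\sinh\rho)\le3s$. For a cusp, with collar $\{y\ge1\}$ and period $1$, it is a Euclidean half-disc of radius at most $1$.
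\end{proof}

Fix a side of $\tau$; a cusp has only one. If $s>0$, a \emph{return arc} is a geodesic arc $\eta$ which is orthogonal to $\tau$ at both ends, leaves and returns on the chosen side, and does not otherwise meet $\tau$. We put $\lambda(\eta)=s\sinh(\ell(\eta)/2)$. If $s=0$, a return arc is a geodesic from the cusp to itself, truncated at the core at both ends, and $\lambda(\eta)=e^{\ell(\eta)/2}$.

When return arcs exist, let $\lambda_0$ be the least value of $\lambda$. For a cusp, $\lambda_0$ is the number $h$ of Theorem \ref{thm:cusp}, and $h\ge2$. Let $\eta_x$ denote a closed curve formed by $\eta$ and an arc of the core of winding number $x>0$.

\begin{lemma}\label{lem:return}
With this notation:
\begin{enumerate}
\item $T(\eta_x)=\lambda(\eta)f_s(x)$;
\item if $\eta$ is not simple, then $\lambda(\eta)\ge\sqrt2\,\lambda_0$;
\item if $\eta$ is simple and $x>1$, then $\eta_x$ is homotopic to a $\lfloor x\rfloor$-corkscrew around $\tau$;
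\item every $k$-systole $\gamma$ satisfies $T(\gamma)\le\lambda_0f_s(k+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $s>0$, the curve has two sides and turns twice by a right angle in the same direction. Multiplying the four matrices gives $T=2\sinh(\ell(\eta)/2)\sinh(xs/2)$. For a cusp normalized as above, the matrix of $\eta_x$ has lower left entry $\lambda$. If its diagonal entries are $a$ and $d$, the ends of the arc of the core lie above $a/\lambda$ and $-d/\lambda$. So $T=|a+d|=\lambda x$.

(2) Take two lifts of $\eta$ that cross, joining lifts $G_1,G_3$ and $G_2,G_4$ of the core. Distinct perpendiculars to one lift do not meet, so the $G_i$ are distinct, and they are in cyclic order. The common perpendicular of $G_i$ and $G_j$ projects to a return arc $\eta_{ij}$.

For a cusp, Ptolemy's relation \cite{Penner} gives
\[
\lambda(\eta)^2=\lambda(\eta_{12})\lambda(\eta_{34})+\lambda(\eta_{14})\lambda(\eta_{23})\ge2\lambda_0^2 .
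\]
If $s>0$, let $G_i$ have endpoints $a_i,b_i$, with $a_1<b_1<\dots<a_4<b_4$. Then $c_{ij}=\cosh(\ell(\eta_{ij})/2)$ satisfies
\[
c_{ij}^2=\frac{(a_j-a_i)(b_j-b_i)}{(b_i-a_i)(b_j-a_j)} .
\]
Ptolemy's identities for the $a_i$ and for the $b_i$, together with the Cauchy--Schwarz inequality, give $c_{13}c_{24}\ge c_{12}c_{34}+c_{14}c_{23}$. So $\cosh(\ell(\eta)/2)$ is at least $\sqrt2$ times its least value, and the same then holds for $\sinh(\ell(\eta)/2)$.

(3) A neighborhood of $\eta$ and the core, on the chosen side, is an essential pair of pants. The ends of $\eta$ are distinct, so $x$ is not an integer. The curve $\kappa=\eta_{x-\lfloor x\rfloor}$ goes around one of the other boundary components, and $\eta_x$ is homotopic to $\kappa*\tau^{\lfloor x\rfloor}$.

(4) By (2), a shortest return arc is simple. Apply (1) and (3) with $k<x<k+1$.
\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:sphere}}\label{sec:main}

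A smoothing may split a curve in two. The following lemma shows that we can always get back to a single curve after losing at most two crossings.

\begin{lemma}\label{lem:key}
Let $D$ be an admissible diagram with one component and $n\ge1$ crossings. Then $D$ has an admissible smoothing which gives one of the following:
\begin{enumerate}[label=\upshape(\alph*)]
\item a single curve with $n-1$ crossings;
\item two disjoint curves, one simple and the other with $n-1$ crossings;
\item two curves which cross, and which a second admissible smoothing joins into a single curve with $n-2$ crossings.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{lem:exists}, admissible smoothings exist, and each of them splits $D$ into two disjoint non-simple curves. Choose one, at a crossing $p$, giving $D'=\alpha\sqcup\beta$, so that the number $V\ge1$ of crossings of $\alpha$ is as small as possible.

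The boundary of a disc face is connected. So a disc face of $D'$ that touches $\alpha$ has all its corners at crossings of $\alpha$. In an angle structure on $D'$ these crossings carry total angle $2\pi V$, so there are fewer than $V$ such faces. Hence there is a variation $v\ne0$, supported on the crossings of $\alpha$, with $v(f)=0$ for every disc face $f$ of $D'$.

Regard $v$ as a variation of $D$ which vanishes at $p$. The faces of $D$ are those of $D'$, except that the face $R$ containing the channel is cut along an arc across the channel. This arc joins $\alpha$ to $\beta$, and so joins two different boundary components of $R$. Cutting along it therefore leaves a single face $f_0$. Replacing $v$ by $-v$ if necessary, we have $v(f_0)\ge0$, while $v(f)=0$ for all other disc faces of $D$.

By Lemma \ref{lem:flatten}, $D$ has an admissible smoothing at a crossing $q$ of $\alpha$. By assumption it splits $D$ into the two loops based at $q$. One of these is a subarc of $\alpha$ and has fewer than $V$ crossings. This contradicts the choice of $p$.
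\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that a $k$-systole $\gamma$ has $n\ge k+2$ self-intersections. Apply Lemma \ref{lem:key} to the diagram of Lemma \ref{lem:geodesic}. We obtain a component of an admissible diagram with $n-1$ or $n-2$ self-crossings. By Lemma \ref{lem:taut}, it is homotopic to a primitive closed geodesic $\gamma'$ with that many self-intersections, hence with at least $k$. As $\gamma'\ne\gamma$, Lemma \ref{lem:geodesic} shows that $\gamma'$ is shorter than $\gamma$, a contradiction. Thus $I(k,X)\le k+1$.

If $I(k,X)=k+1$, then some $k$-systole is also a $(k+1)$-systole. Every $(k+1)$-systole has this same length, so it is a $k$-systole. Hence $I(k+1,X)=k+1$.
\end{proof}

On the thrice punctured sphere, the arithmetic of traces tells us how much length each step saves.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
We have $Y=\HH/\Gamma(2)$, where $\Gamma(2)$ consists of the matrices $M=I+2N$ in $\mathrm{SL}_2(\mathbb Z)$ with $N$ integral. The condition $\det M=1$ gives
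\begin{equation}\label{eq:trace}
\tr M=2-4\det N .
\end{equation}
So $T\equiv2\pmod4$ for all curves. The map $M\mapsto N\bmod2$ is a homomorphism to an abelian group of exponent $2$, and by \eqref{eq:trace} it determines $\tr M$ modulo $8$.

We prove by induction that $T(\gamma)\ge4n+2$ for a closed geodesic $\gamma$ with $n\ge1$ self-intersections. For simple curves we use the trivial bound $T\ge2$. Apply Lemmas \ref{lem:geodesic} and \ref{lem:key}. In cases (a) and (b) we get a curve $\gamma'$ with $n-1$ self-intersections and $T(\gamma')<T(\gamma)$. So $T(\gamma)\ge T(\gamma')+4\ge4n+2$.

In case (c), let $A,B\in\Gamma(2)$ be matrices of positive trace representing the two loops at the first crossing that is smoothed. Then $AB$ represents $\gamma$, and $AB^{-1}$ represents the other smoothing at that crossing. So $|\tr AB^{-1}|\le|\tr AB|$ by Lemma \ref{lem:geodesic}. Since $\tr AB+\tr AB^{-1}=\tr A\tr B>0$, it follows that $\tr AB>0$.

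The final curve $\gamma'$ is represented by $AB'$, where $B'$ is conjugate in $\Gamma(2)$ to $B^{\pm1}$. By Lemma \ref{lem:taut}, $A$ and $B'$ are hyperbolic and their oriented axes cross, say at angle $\theta$. If $a$ and $b$ are their translation lengths, then
\[
\tr AB'=2\cosh\tfrac a2\cosh\tfrac b2+2\sinh\tfrac a2\sinh\tfrac b2\cos\theta>0 .
\]
The matrices $AB$ and $AB'$ have the same image under the homomorphism above. Therefore $T(\gamma)\equiv T(\gamma')\pmod8$, and so
\[
T(\gamma)\ge T(\gamma')+8\ge4(n-2)+10=4n+2 .
\]

The matrix $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)^k\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ represents a $k$-corkscrew and has trace $4k+2$. So a $k$-systole with $n\ge k$ self-intersections satisfies $4n+2\le T\le4k+2$. This forces $n=k$ and $T=4k+2$.
\end{proof}

\section{The proof of Theorem \ref{thm:cusp}}\label{sec:cusp}

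In this section, the constants $c,c'>0$ and those implicit in $O(\cdot)$ are universal, and $k$ is larger than a universal constant. The cusp serves only to bound the length of a $k$-systole. We therefore prove the following statement, which holds on every surface.

\begin{proposition}\label{prop:short}
There are universal constants $c_0\in(0,1]$ and $k_0$ with the following property. If $k\ge k_0$ and a $k$-systole $\gamma$ satisfies
\begin{equation}\label{eq:short}
T(\gamma)\le c_0\,(k/\log k)^3,
\end{equation}
then $\gamma$ is a $k$-corkscrew around the core of a collar.
\end{proposition}

\begin{proof}
Write $L=\log k$ and $\ell=\ell(\gamma)$. Since $e^{\ell/2}\le T(\gamma)$, we have $\ell\le6L$. The constant $c_0$ is chosen in Step 3, and no other constant depends on it.

\smallskip
\noindent\textit{Step 1: at most three strands matter.}
The collars cut out at most $\ell$ strands from $\gamma$. The rest of $\gamma$ can be divided into $O(L)$ pieces, each much shorter than the injectivity radius outside the collars. Two pieces meet at most once, so $\gamma$ has $O(L^2)$ self-intersections outside the collars.

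Call a strand \emph{long} if $F\ge k^{0.8}$, and \emph{short} otherwise. By \eqref{eq:short} there are $r\le3$ long strands. We now apply Lemma \ref{lem:strand}. A short strand has winding number at most $2k^{0.8}$. If it is returning, it meets any strand $O(k^{0.8})$ times. If it is transverse, the core of its collar has length at least $k^{-0.8}$. All strands in that collar then have winding number at most $6Lk^{0.8}$, and any two meet $O(Lk^{0.8})$ times. Altogether,
\begin{equation}\label{eq:long}
\text{at least $k-O(k^{0.9})$ self-intersections involve only long strands.}
\end{equation}

Denote the long strands by $\sigma_j$. Let $w_j$ be their winding numbers and $s_j$ the parameters of their collars, and put $F_j=F(\sigma_j)$. The long strands produce at most $3\sum w_j+3$ intersections, so some $w_j$ is at least $k/10$. Since $w_js_j\le\ell$,
\begin{equation}\label{eq:supper}
s:=\min_js_j\le60L/k .
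\end{equation}
Let $\sigma$ be a long strand whose collar $\CC$ has parameter $s$.

\smallskip
\noindent\textit{Step 2: comparison with a corkscrew.}
In Steps 2 and 3 we suppose that $r\ge2$. Put $\Pi=\prod_jF_j$ and write $e^{\ell/2}=\Lambda\Pi$. The arcs of $\gamma$ between long strands have total length $2\log\Lambda$. One of the two arcs adjacent to $\sigma$ therefore has length at most $\log\Lambda$. Follow it from $\sigma$ until it first meets a collar, go once around the boundary of that collar, and come back.

This path has length at most $2\log\Lambda+1$ and crosses no geodesic core. In $\HH$ it joins two distinct lifts of $\CC$, on the same side. Indeed, the first segment ends on a different lifted collar by convexity, and the stabilizer of that collar moves the initial one. Using $se^\rho\le2$, we get a return arc with $\lambda\le e^{1/2}\Lambda$. Lemma \ref{lem:return}(4) now gives $\Lambda\Pi\le2\Lambda f_s(k+1)$, that is,
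\[
\Pi\le2f_s(k+1).
\]

We have $\Pi\ge k^{1.6}$ and $f_s(k+1)\le(k+1)e^{(k+1)s/2}$. It follows that $s\ge L/k$. Put $u=1/s$. Together with \eqref{eq:supper} and \eqref{eq:short}, we obtain
\begin{equation}\label{eq:upper}
\frac{k}{60L}\le u\le\frac kL,\qquad \Pi\le4u\,e^{ks/2},\qquad \Pi\le60^3c_0\,u^3 .
\end{equation}

\smallskip
\noindent\textit{Step 3: there is only one long strand.}
Put $W_j=w_j$ if $s_j<3s$, and $W_j=3w_j$ if $s_j\ge3s$. Since $f_{3s}(w)=f_s(3w)/3$, Lemma \ref{lem:strand} gives $F_j\ge f_s(W_j)/6$. Call $\sigma_j$ \emph{major} if $W_j\ge u$, or if it is transverse and $s_j<3s$. In either case
\begin{equation}\label{eq:major}
F_j\ge c\,u\,e^{W_js/2}.
\end{equation}
Let $m$ be the number of major strands, and let $\Omega$ be the sum of their $W_j$.

In the collars with $s_j\ge3s$, the long strands produce at most $\sum W_j+3$ intersections, and the non-major ones contribute $O(u)$ to this sum. In the other collars, a non-major long strand is returning with $w_j<u$, so it takes part in $O(u)$ intersections with long strands. The major strands there produce at most $m\sum W_j+3$ intersections among themselves. As $k^{0.9}=O(u)$, we deduce from \eqref{eq:long} that
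\[
k\le m\Omega+O(u).
\]
In particular $m\ge1$, and $\Omega s\ge ks/m-O(1)$. By \eqref{eq:major}, the product of the $F_j$ over the major strands is at least $c'u^me^{ks/(2m)}$.

If $m=1$, there is a second long strand, so $\Pi\ge c'k^{0.8}u\,e^{ks/2}$. This contradicts \eqref{eq:upper}. If $m=2$, then $c'u^2e^{ks/4}\le\Pi\le4u\,e^{ks/2}$. Hence $e^{ks/4}\ge c'u/4$ and $\Pi\ge(c')^2u^3/4$. If $m=3$, then $\Pi\ge c'u^3$. For $c_0$ small enough, both of these contradict the last inequality in \eqref{eq:upper}. Thus $r=1$.

\smallskip
\noindent\textit{Step 4: the rest of $\gamma$ follows a simple arc.}
By \eqref{eq:long}, the only long strand $\sigma$ is returning, with winding number $w\ge k-O(k^{0.9})$. By \eqref{eq:supper}, a transverse strand of $\CC$ would be long. So if $\CC$ is the collar of a geodesic, $\gamma$ does not cross that geodesic. Hence $\gamma$ is homotopic to $\eta_x$, where $\eta$ is the return arc determined by $\gamma\setminus\sigma$.

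We claim that $x=w+O(1)$. Lift $\sigma$ to a lifted collar $\widetilde\CC$ and extend it to the axis of the corresponding element $g\in\Gamma$. The forward ray after the strand and the set $g\widetilde\CC$ are convex, meet each other, and avoid the interior of $\widetilde\CC$. By Lemma \ref{lem:strand}(3), their union projects to an interval of winding number at most $6$. This interval contains the projection of the end of the strand and the foot of the lift of $\eta$. The same holds at the other end, which proves the claim.

The logarithmic derivative of $f_s$ at $y$ is at most $s/2+1/y$, and $x\ge k-O(k^{0.9})$. So parts (1) and (4) of Lemma \ref{lem:return} give
\[
\frac{\lambda(\eta)}{\lambda_0}\le\frac{f_s(k+1)}{f_s(x)}\le\exp\bigl(O(k^{-0.1}L)\bigr)<\sqrt2 .
\]
By parts (2) and (3) of the same lemma, $\eta$ is simple and $\gamma$ is a $\lfloor x\rfloor$-corkscrew. In particular $\lfloor x\rfloor\ge k$. If $\lfloor x\rfloor>k$, then $\eta_{x-1}$ gives a shorter geodesic with at least $k$ self-intersections. Hence $\lfloor x\rfloor=k$.
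\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Lemma \ref{lem:return}(4), applied to the cusp, gives $T(\gamma)\le h(k+1)$. If $C$ is large enough, the hypothesis on $k$ implies both $k\ge k_0$ and $h(k+1)\le c_0(k/\log k)^3$. By Proposition \ref{prop:short}, $\gamma$ is a $k$-corkscrew, and so it has exactly $k$ self-intersections.

Suppose that it winds around a geodesic of length $s>0$. Its return arc has length at least $2\rho+1$, so $\lambda(\eta)\ge1$. Thus $f_s(k)\le h(k+1)$, which gives $\sinh(ks/2)\le h\,ks$. Hence $ks=O(\log h)$.
\end{proof}

\section{Corollary and remarks}\label{sec:remarks}

\begin{proof}[Proof of Corollary \ref{cor:top}]
The area of an embedded horoball neighborhood of a cusp equals the length of its boundary. So $h\le2\pi(2g-2+n)$, and Theorem \ref{thm:cusp} applies.
\end{proof}

The next example shows that the threshold in Theorem \ref{thm:cusp} has the right order for conclusion (2).

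\begin{example}\label{ex:sharp}
For every large $k$, we construct a surface with one cusp on which $k$ is comparable to $\sqrt h\,(\log h)^{3/2}$ and no $k$-systole is a corkscrew.

Let $A$ be a large constant, fixed below, and define $s$ by $e^{ks/4}=A/s$. Then $s$ is asymptotic to $4(\log k)/k$. Let $P$ be the pair of pants with boundary lengths $s,1,1$, and let $Q$ be the one with a cusp and boundary lengths $1$ and $B>1$. Glue them along a curve of length $1$, and attach funnels to the other boundary curves. The resulting surface $X$ has systole $s$, realized by a boundary curve $\tau$ of $P$. The computation in the proof of \cite[Lemma 4.1]{Vo} shows that the maximal horoball does not reach the gluing curve, and that $h=2\cosh\frac12+2\cosh\frac B2$. So $h$ can be given any large value.

Let $\eta$ be the simple return arc of $\tau$ in $P$. Its ends are antipodal on $\tau$, and $\lambda(\eta)f_s(\frac12)=2\cosh\frac12$. So the part of $\eta$ outside the collar has length $O(1)$. Let $\delta$ be the primitive geodesic homotopic to $\eta_{m+1/2}*\eta_{m+3/2}$, where both factors wind in the same direction.

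The lifts of $\tau\cup\eta$ form a planar tree, in which this curve lifts to a reduced path. Suppose that the path leaves a lift of $\tau$ along a lift of $\eta$. Then its end at infinity lies between the far ends of the two neighboring lifts of $\eta$. By Lemma \ref{lem:strand}(3), $\delta$ therefore has two returning strands, on the same side of $\tau$, with winding numbers $m+O(1)$. Counting linked translates, each has at least $m-O(1)$ self-intersections, and they meet at least $2m-O(1)$ times. So $\delta$ has at least $k$ self-intersections for some $m=k/4+O(1)$. By Lemma \ref{lem:strand}(1), there is a universal constant $C_1$ such that
\[
T(\delta)\le C_1e^{ks/4}/s^2=C_1A/s^3 .
\]

Now consider a corkscrew with at least $k$ self-intersections. If it winds around the cusp, then $T\ge kh$. If it winds around a geodesic of length $s'\ge s$, the collar theorem gives $\sinh(\ell(\eta')/2)\ge1/\sinh(s'/2)$ for its return arc $\eta'$. Then
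\[
T\ge\frac{2\sinh(ks'/2)}{\sinh(s'/2)}\ge\frac{2\sinh(ks/2)}{\sinh(s/2)}\ge\frac{e^{ks/2}}{s}=\frac{A^2}{s^3}.
\]
Take $A=2C_1$ and $h=A^2/(ks^3)$. Then $\delta$ is shorter than all these corkscrews, and $h$ is comparable to $k^2/(\log k)^3$, as required.
\end{example}

\begin{remark}\label{rem:open}
It remains open whether $I(k,X)=k$ for all $k$ and all $X$. Our proof loses a second crossing only in case (c) of Lemma \ref{lem:key}, and this case can be avoided under a simple condition.

Orient the curve, and call a corner \emph{unoriented}, as in \cite{ANC}, if its sides both point towards the crossing or both point away from it. Suppose that no disc face has more than two unoriented corners. Put $v=e-\pi$ on the unoriented corners and $v=e$ on the others. This is a variation, and $v(f)>0$ on every disc face by (A2). The proof of Lemma \ref{lem:flatten} then rounds off two unoriented corners, so the curve stays connected and we are in case (a). The number of unoriented corners of a disc face is even. Hence the diagram of a $k$-systole with $k+1$ self-intersections, if there is one, has a disc face with at least four unoriented corners.
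\end{remark}

\end{document}
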